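\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\p{\partial}
\def\ep{\varepsilon}
\def\vt{\vartheta}
\def\cU{\mathcal U}
\def\cG{\mathcal G}
\def\cF{\mathcal F}
\def\cR{\mathcal R}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[The 3D inviscid Lin--Zhang system]{Global existence for the 3D inviscid
Lin--Zhang system for small initial data with zero potential vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3D incompressible Euler equations with the capillary stress
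$-\nabla\phi\otimes\nabla\phi$ of a transported scalar, near the layered
equilibrium $\phi=x_3$. With viscosity, small data global existence is a theorem
of Lin and Zhang. We remove the viscosity: a small, smooth, localized solution is
global and decays if and only if its potential vorticity vanishes, and it then
scatters to a family of 2D linear waves. If the potential vorticity has size
$\delta$, the lifespan is at least $c/\delta$. The proof combines a null
structure, a weighted energy estimate and a horizontal scaling vector field. It
also gives global existence for 3D incompressible Hookean elastodynamics near a
deformation tensor of rank two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of an ideal incompressible fluid in
$\R^3$ that carries an order parameter $\phi$ with energy $\frac12|\nabla\phi|^2$.
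The velocity $u$, the pressure $P$ and $\phi$ satisfy
\begin{equation}\label{LZ}
\left\{\begin{aligned}
&\p_tu+u\cdot\nabla u+\nabla P=-\dv(\nabla\phi\otimes\nabla\phi),\\
&\p_t\phi+u\cdot\nabla\phi=0,\qquad \dv u=0 .
\end{aligned}\right.
\end{equation}
This is the inviscid form of the MHD-type complex fluid model of Lin and Zhang
\cite{LZ1,LZ2}, and an incompressible form of the Euler--Korteweg system. We
perturb the equilibrium $(u,\phi)=(0,x_3)$, in which the level sets of $\phi$ are
horizontal planes. Motions along the level sets meet no restoring force, as the
following case of Ertel's classical theorem shows.

\begin{lemma}\label{ertel}
The potential vorticity $q:=\curl u\cdot\nabla\phi$ satisfies
$\p_tq+u\cdot\nabla q=0$.
\end{lemma}

\begin{proof}
Let $D_t=\p_t+u\cdot\nabla$ and $\omega=\curl u$. Then
$D_t\omega=\omega\cdot\nabla u-\nabla\Delta\phi\times\nabla\phi$ and
$D_t\p_i\phi=-\p_iu\cdot\nabla\phi$. Hence $D_t(\omega\cdot\nabla\phi)=0$.
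\end{proof}

\subsection{Symmetrizing the system (\ref{LZ})}
Write $x=(x_h,x_3)$ and let $(r,\vt)$ be the polar coordinates of $x_h$. The
subscript $h$ marks horizontal components and operators; for example,
$\curl_hv=\p_1v_2-\p_2v_1$. Put
\[
b=\nabla\phi-e_3,\qquad U=(u,b),\qquad p=P+|\nabla\phi|^2,
\]
\[
A_af=\sum_ja_j\nabla f_j-a\dv f=\sum_k(a\times e_k)\times\p_kf .
\]
Then (\ref{LZ}) reads $D_tu+\nabla p=A_{\nabla\phi}b$, $D_tb=-A_{\nabla\phi}u$.
That is,
\begin{equation}\label{main}
(\p_t-L)U=B(U,U)-(\nabla p,0),\qquad \dv u=0,\quad\curl b=0,
\end{equation}
where $LU=(A_{e_3}b,-A_{e_3}u)$ and
\[
B(U',U)=\big(-u'\cdot\nabla u+A_{b'}b,\ -u'\cdot\nabla b-A_{b'}u\big).
\]
We arrange $U$ into two \emph{blocks} $(v,c)\in\R^2\times\R$,
\[
W=(u_h,b_3),\qquad V=(b_h,-u_3).
\]
On each block, $L$ is the operator of 2D acoustics:
$L(v,c)=(\nabla_hc,\dv_hv)$. Thus $x_3$ is only a parameter for the linear flow,
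and the best decay one can expect is $t^{-1/2}$. The part of a block that does
not propagate is $\curl_hv$. We have
\begin{equation}\label{constraint}
\curl_hu_h=q-b\cdot\curl u,\qquad\curl_hb_h=0,\qquad \p_3V=LW .
\end{equation}

\subsection{Statement of the main result}
Let $\Omega f=\p_\vt f-e_3\times f$ for vector fields and $\Omega f=\p_\vt f$ for
scalars. Let $S_0=t\p_t+r\p_r$, and define $S$ by
\[
SW=S_0W,\qquad SV=(S_0+1)V,\qquad Sq=(S_0+1)q .
\]
If $\alpha$ is a word of length $|\alpha|$ in $\p_1,\p_2,\p_3,\Omega,S$, then
$U^\alpha$ and $q^\alpha$ denote the results of applying it to $U$ and $q$. At
$t=0$ only spatial derivatives occur. We write $\|\cdot\|$ for the $L^2$ norm,
and set
\[
\jb y=1+|y|,\qquad m=1+\min(|t-r|,t).
\]

\begin{thm}
Let $0<s\le1/16$. There is $\bar\ep>0$ with the following property. Let the
initial data satisfy $\dv u(0)=0$, $\jb r^sU^\alpha(0)\in L^2$ for all $\alpha$,
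and
\begin{equation}\label{data}
\sum_{|\alpha|\le16}\|\jb r^sU^\alpha(0)\|\le\ep\le\bar\ep .
\end{equation}
Assume that $q(0)$ is supported in $\{r\le1\}$, and put
$\delta^2=\sum_{|\alpha|\le14}\|q^\alpha(0)\|^2$.

\textup{(i)} The system \textup{(\ref{LZ})} has a unique smooth solution for
$0\le t\le\ep/\delta$, and
\begin{equation}\label{bounds}
\begin{gathered}
\sum_{|\alpha|\le12}\|U^\alpha(t)\|
+\jb t^{-s/6}\sum_{|\alpha|\le16}\|U^\alpha(t)\|\lesssim\ep,\\
\sum_{|\alpha|\le8}|U^\alpha(t,x)|\lesssim\ep\,\jb t^{-1/2}m^{-1/2}.
\end{gathered}
\end{equation}

\textup{(ii)} If $q(0)=0$, the solution is global, \textup{(\ref{bounds})} holds
for all $t\ge0$, and there is $U_+\in H^{12}$ such that
\begin{equation}\label{scat}
\|U(t)-e^{tL}U_+\|_{H^{12}}\lesssim\ep^2\jb t^{-s/2}.
\end{equation}
Each component of $e^{tL}U_+$ solves $(\p_t^2-\Delta_h)f=0$.

\textup{(iii)} Conversely, if the solution is global and
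$\|U(t)\|_{W^{1,\infty}}\to0$, then $q(0)=0$.
\end{thm}

\begin{remark}
The condition $q(0)=0$ holds whenever the fluid starts from rest, whatever
$\phi(0)$ is. It also holds when $u(0)$ is the divergence free part of
$\lambda\nabla\phi(0)$ for some function $\lambda$. No symmetry and no weight in
$x_3$ are required. Taking $\ep=\bar\ep$ shows that the lifespan is always at
least $\bar\ep/\delta$. For $\delta>0$, we do not know whether the solution stays
smooth after that time.
\end{remark}

The same proof applies to a fluid with two frozen-in fields,
\begin{equation}\label{el}
\left\{\begin{aligned}
&\p_tu+u\cdot\nabla u+\nabla p=F_1\cdot\nabla F_1+F_2\cdot\nabla F_2,\\
&\p_tF_k+u\cdot\nabla F_k=F_k\cdot\nabla u,\qquad\dv u=\dv F_k=0,\quad k=1,2.
\end{aligned}\right.
\end{equation}
With one field this is ideal MHD, and with three it is Hookean elastodynamics.
Small data global existence is known in those two cases \cite{BSS,ST}. We treat
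the remaining one.

\begin{theorem}\label{rank2}
Let $U=(u,F_1-e_1,F_2-e_2)$, with $L,\Omega,S$ as in the Appendix, and let
$0<s\le1/16$. Suppose that the data are divergence free, that $[F_1,F_2]=0$ at
$t=0$, that $\jb r^sU^\alpha(0)\in L^2$ for all $\alpha$, and that
\textup{(\ref{data})} holds with $\bar\ep$ small enough. Then
\textup{(\ref{el})} has a unique global smooth solution, which satisfies
\textup{(\ref{bounds})} and \textup{(\ref{scat})}.
\end{theorem}

The bracket condition is the usual compatibility condition of elasticity. It
holds whenever $F_1,F_2$ are the images of $e_1,e_2$ under a volume preserving
deformation.

\subsection{Previous results}
With a viscous term $\Delta u$ added to (\ref{LZ}), global existence near
$(0,x_3)$ was proved by Lin and P.~Zhang \cite{LZ1}. Lin and T.~Zhang \cite{LZ2}
gave a simpler proof, for $U(0)$ small in $H^2$. Both arguments rest on the
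dissipation. In two dimensions, (\ref{LZ}) is ideal MHD, and inviscid global
existence goes back to Bardos, Sulem and Sulem \cite{BSS}. In three dimensions the
two systems are different, and we know of no earlier global result for small
solutions of (\ref{LZ}).

For 2D quasilinear wave equations satisfying the null conditions, global
existence is due to Alinhac \cite{Al}, who introduced the ghost weight. For 2D
incompressible elastodynamics, Lei, Sideris and Zhou \cite{LSZ} proved almost
global existence. Lei \cite{Lei} and X.~Wang \cite{W} proved global existence,
and Cai, Lei, Lin and Masmoudi \cite{CLLM} made it uniform in the viscosity. We
use two ideas from these works: the pressure can be estimated as a nonlocal null
form \cite{LSZ,CLLM}, and a constraint can make a non-propagating mode quadratic
\cite{LSZ,W}.

The closest setting to ours is that of Cai and F.~Wang \cite{CW}. They treat 3D
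Hookean elastodynamics in a thin periodic slab by anisotropic energies and ghost
weights. In our problem $x_3$ ranges over $\R$, and the linear operator contains
no vertical derivative at all. Lifespans governed by the vorticity alone were
obtained by Ionescu and Lie \cite{IL} for the Euler--Maxwell system, and by Hou
and Yin \cite{HY} for the 2D Chaplygin gas.

\subsection{The main idea of the proof}
In each vertical plane, (\ref{LZ}) reduces to 2D MHD. An outgoing wave is then an
Alfv\'en wave, and it does not interact with itself, however it depends on $x_3$.
This null structure is shared by the nonlinearity, the pressure and the
constraint (\ref{constraint}). The horizontal scaling $S$ is not a symmetry of
(\ref{LZ}), but its commutators are again null forms.

Two difficulties remain. First, vertical derivatives gain no decay away from the
cone $r=t$. In the quadratic terms, however, $\p_3$ is always multiplied by a
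component of $V$, and $\p_3V=LW$ does gain. The same exchange of vertical for
horizontal derivatives is used in \cite{LZ2}.

Second, near the cone, the usual estimates give only the non-integrable rate
$t^{-1}$ for the undifferentiated good components. To improve it, we use a weight
that grows outside the cone and decays inside, as in \cite{LR,Li}. This weight is
not a Muckenhoupt weight uniformly in time, so the weighted Calder\'on--Zygmund
theory does not control the pressure. We use instead that quadratic terms are
integrable in $x_3$, which improves the tail of the kernel by half a power.

\subsection{Outline}
Section \ref{prelim} reduces the existence statement to two propositions. The
first is proved in Section \ref{energy}. Section \ref{linear} contains the linear
estimates, and Section \ref{improve} uses them to prove the second. Section
\ref{asym} treats the asymptotic behavior. The Appendix proves Theorem
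\ref{rank2}.

\section{Preliminary}\label{prelim}

\subsection{Notations}
Implicit constants depend only on $s$. We set $\eta=s/12$ and $t_0=2^{16}$. The
cylindrical frame is $e_r,e_\vt,e_3$, and $v^\perp=(-v_2,v_1)$. For a function
$f$ on $\R^3$, we define two functions of $x_h$:
\[
|f|_*=\|f(x_h,\cdot)\|_{L^2(\R)},\qquad[f]=|f|_*+\|f(x_h,\cdot)\|_{L^1(\R)}.
\]
They satisfy
\begin{equation}\label{vertical}
\sup_{x_3}|f|^2\le2|f|_*|\p_3f|_*,\qquad[fg]\lesssim(|f|_*+|\p_3f|_*)|g|_* .
\end{equation}
Norms of functions of $x_h$ are taken over $\R^2$.

The \emph{good components} $GU$ are the quantities $v_r+c$ and $v_\vt$, for each
block $(v,c)$. Explicitly, $GU=(u_r+b_3,u_\vt,b_r-u_3,b_\vt)$. The matrix $G$
depends only on $\vt$, and $\p_\vt GU=G\Omega U$. We put
\begin{gather*}
\cU_k=\sum_{|\alpha|\le k}|U^\alpha|_*,\qquad
\cG_k=\sum_{|\alpha|\le k}|GU^\alpha|_*,\qquad
Z_k^2=\sum_{|\alpha|\le k}\|q^\alpha\|^2,\\
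\cF_k=\sum_{|\alpha|\le k}\big(|(\p_t-L)U^\alpha|_*
+|\curl_hu_h^\alpha-q^\alpha|_*\big).
\end{gather*}
The energy weight is $w=w(r-t)$, where
\[
w(y)=\jb y^{2s}\quad(y\ge0),\qquad w(y)=\jb y^{-2\eta}\quad(y\le0).
\]
It is locally Lipschitz, and
\begin{equation}\label{weight}
\begin{gathered}
w'(y)\sim\jb y^{-1}w(y),\qquad w(y)\le\jb{y-y'}^{2s+2\eta}w(y'),\\
w(r-t)\ge\jb t^{-2\eta}\jb{(r-t)_+}^{2s}.
\end{gathered}
\end{equation}

\subsection{Weighted estimates}
The letter $\cR$ denotes any matrix Fourier multiplier whose symbol is smooth on
$\R^3\setminus\{0\}$ and homogeneous of degree zero.

\begin{lemma}\label{riesz}
Let $0\le a<1/2$, and let $\mu=\mu(x_h)>0$ satisfy
$\mu(x_h)\lesssim\jb{x_h-y_h}^a\mu(y_h)$. Then
$\|\mu\,\cR f\|\lesssim\|\mu\,[f]\|$. In particular, this holds for
$\mu=w^{1/2}$, uniformly in $t$.
\end{lemma}

\begin{proof}
Split the kernel of $\cR$ as $K_0+K_1$ by a smooth cutoff, with $K_0$ supported
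in the unit ball and $|K_1|\lesssim\jb x^{-3}$. The Fourier transform of $K_0$ is
a bounded function convolved with a Schwartz function, so $K_0*$ is bounded on
$L^2$. The weight $\mu$ is comparable to a constant on vertical cylinders of
bounded width. Decomposing $f$ into such cylinders gives
$\|\mu\,K_0*f\|\lesssim\|\mu f\|$.

For $K_1$ we have $|K_1|_*\lesssim\jb{x_h}^{-5/2}$. Young's inequality in $x_3$
gives
\[
\mu(x_h)|K_1*f|_*(x_h)\lesssim
\int_{\R^2}\jb{x_h-y_h}^{a-5/2}\mu(y_h)[f](y_h)\,dy_h .
\]
The last kernel is integrable on $\R^2$, since $a<1/2$.
\end{proof}

\begin{lemma}\label{sobolev}
For $r=|x_h|>0$ and $\lambda>0$,
\[
|f|_*^2(x_h)\lesssim\frac1r\sum_{j=0,1}\int_{r\le|y_h|\le r+\lambda}
\big(\lambda^{-1}|\p_\vt^jf|_*^2+\lambda|\p_r\p_\vt^jf|_*^2\big)\,dy_h .
\]
\end{lemma}

\begin{proof}
Combine $H^1(\mathbb S^1)\subset L^\infty$ with
$|g(r)|^2\lesssim\int_r^{r+\lambda}(\lambda^{-1}|g|^2+\lambda|g'|^2)$. Both hold
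for functions with values in a Hilbert space.
\end{proof}

\subsection{Bootstrap assumption and proof of the main theorem}
Apart from the Leray projection, (\ref{main}) is symmetric hyperbolic, and we use
the standard local theory of such systems \cite{Ma}. There is a unique local
solution with $U,\nabla p\in C_tH^k$ for all $k$, and it continues as long as
$\int\|\nabla U\|_{L^\infty}dt<\infty$. On its interval of existence,
$\jb r^sU^\alpha\in C_tL^2$ for every $\alpha$. This is the usual persistence of
regularity, by induction on the number of letters $\Omega,S$ in $\alpha$: the
commuted equations below are linear in the terms with the most such letters, and
Lemma \ref{riesz} applies uniformly to the weights $\min(\jb r,R)^s$.

Let $\ep_1=\ep^{3/4}$ and let $T\le\ep/\delta$ be finite. We assume that, on
$[0,T]$,
\begin{equation}\label{boot}
\begin{gathered}
\cU_9\le\ep_1\jb t^{-1/2}m^{-1/2},\qquad\cG_9\le\ep_1\jb t^{-1},\\
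Z_{11}\le2\delta,\qquad\operatorname{supp}q(t)\subset\{r\le2\}.
\end{gathered}
\end{equation}
If $\delta=0$, then $q\equiv0$ and the second line is trivial. In all cases
$\delta t\le\ep$ on $[0,T]$.

\begin{proposition}[Energy estimate]\label{prop1}
Under \textup{(\ref{boot})},
\begin{equation}\label{en}
\|w^{1/2}\cU_{16}\|+\jb t\,\|w^{1/2}\cF_{14}\|\lesssim\ep\jb t^{\eta}.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop2}
Under \textup{(\ref{boot})},
\begin{gather}
\|\cF_{12}\|\lesssim\ep^2\jb t^{-1-s/2},\qquad\|\cU_{12}\|\lesssim\ep,\label{low}\\
\cU_9\lesssim\ep\jb t^{-1/2}m^{-1/2},\qquad\cG_9\lesssim\ep\jb t^{-1},\label{dec}\\
Z_{11}\le3\delta/2,\qquad\operatorname{supp}q(t)\subset\{r\le3/2\}.\label{qimp}
\end{gather}
\end{proposition}

\begin{proof}[Proof of part \textup{(i)} and of global existence in \textup{(ii)}]
By Sobolev embedding, (\ref{boot}) holds for small $T$. For small $\bar\ep$, the
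bounds (\ref{dec}) and (\ref{qimp}) improve (\ref{boot}). They also control
$\|\nabla U\|_{L^\infty}$. By continuity, the solution exists and satisfies
(\ref{boot}) up to time $\ep/\delta$, and for all time if $\delta=0$. The
estimates (\ref{bounds}) follow from (\ref{en})--(\ref{dec}), (\ref{vertical})
and (\ref{weight}).
\end{proof}

\section{Energy Estimate}\label{energy}

\subsection{Identifying the null structure}
Consider a bilinear expression
\[
Q(U',U)=\sum_k\sigma_Q(e_k;U',\p_kU),
\]
where $\sigma_Q(\xi;U',U)$ is trilinear with constant coefficients. We call $Q$ a
\emph{null form} if
\begin{itemize}
\item[(a)] for every $\vt$, we have $\sigma_Q(\xi;U',U)=0$ whenever
$\xi\perp e_\vt$ and $GU'=GU=0$;
\item[(b)] $\sigma_Q(e_3;U',U)$ depends on $U'$ only through its block $V'$.
\end{itemize}

\begin{lemma}\label{pointwise}
A null form satisfies
\begin{align}
|\sigma_Q(\xi;U',U)|&\lesssim|GU'||U|+|U'||GU|,\qquad\xi\in\{e_r,e_3\},\label{n0}\\
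|Q(U',U)|&\lesssim|GU'||\nabla U|+|U'||G\nabla U|
+r^{-1}|U'|(|\Omega U|+|U|),\label{n1}\\
|Q(U',U)|&\lesssim|U'||\nabla_hU|+|V'||\p_3U|.\label{n2}
\end{align}
\end{lemma}

\begin{proof}
Every $U$ lies within $O(|GU|)$ of the kernel of $G$, so (a) gives (\ref{n0}).
For (\ref{n1}), write
\[
Q=\sigma_Q(e_r;U',\p_rU)+\sigma_Q(e_3;U',\p_3U)+r^{-1}\sigma_Q(e_\vt;U',\p_\vt U).
\]
Finally, (\ref{n2}) follows from (b).
\end{proof}

We split $B=B_0+B_1$ and $C(U',U):=b'\cdot\curl u=C_0+C_1$, where
\[
B_1(U',U)=(b_h'^\perp\cdot\nabla_h)b_h^\perp,\qquad
C_1(U',U)=(b_h'^\perp\cdot\nabla_h)u_3 .
\]
Here $B_1$ is placed in the $u_h$ component, and its other components are zero.

\begin{lemma}\label{null}
$B_0,B_1,C_0,C_1$ are null forms. If $\dv u'=0$ and $\curl b'=0$, then
\begin{equation}\label{flux}
2U\cdot B(U',U)=\sum_k\p_k\big(U\cdot\sigma_B(e_k;U',U)\big).
\end{equation}
\end{lemma}

\begin{proof}
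The symbols of $B$ and $C$ are
\begin{align*}
\sigma_B&=\big(-(u'\cdot\xi)u+(b'\times\xi)\times b,\
-(u'\cdot\xi)b-(b'\times\xi)\times u\big),\\
\sigma_C&=(b'\times\xi)\cdot u .
\end{align*}
Property (b) is evident. The condition $GU=0$ says that $u,b\perp e_\vt$,
$u=-e_\vt\times b$ and $b=e_\vt\times u$. If also $GU'=0$ and $\xi\perp e_\vt$,
then $b'\times\xi=\lambda e_\vt$ with
$\lambda=\xi\cdot(e_\vt\times b')=-u'\cdot\xi$. Hence
\[
\sigma_B=\lambda(u+e_\vt\times b,\ b-e_\vt\times u)=0,\qquad
\sigma_C=\lambda u_\vt=0 .
\]
The forms $B_1,C_1$ contain no $\p_3$, and $b_h'^\perp\cdot\xi_h=0$ when $b_h'$
and $\xi_h$ are both radial. So all four forms are null.

The matrix $U\mapsto\sigma_B(e_k;U',U)$ is symmetric. Its divergence in $k$
vanishes, because $\dv u'=0$ and $\sum_k\p_kb'\times e_k=-\curl b'=0$. This
proves (\ref{flux}).
\end{proof}

\subsection{The commuted equations}

\begin{lemma}\label{commute}
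For every $\alpha$, we have $\dv u^\alpha=0$, $\curl b^\alpha=0$ and
\begin{equation}\label{p3V}
|\p_3V^\alpha|\lesssim|\nabla_hU^\alpha|.
\end{equation}
Moreover,
\begin{align}
(\p_t-L)U^\alpha&=B(U,U^\alpha)+\sum\cR\,Q(U^\beta,U^\gamma),\label{eqa}\\
\curl_hu_h^\alpha-q^\alpha&=\sum Q(U^\beta,U^\gamma),\label{cona}\\
(\p_t+u\cdot\nabla)q^\alpha&=-\sum u^\beta\cdot\nabla q^\gamma.\label{qa}
\end{align}
The sums are finite, each $Q$ is a null form, and $|\beta|+|\gamma|\le|\alpha|$.
In \textup{(\ref{eqa})} we have $|\gamma|\le\max(|\alpha|-1,0)$, and in
\textup{(\ref{qa})} we have $|\gamma|<|\alpha|$.
\end{lemma}

\begin{proof}
Translations and horizontal rotations preserve the constraints, commute with $L$,
and obey the Leibniz rule on $B_i$ and $C_i$. It remains to study $S$. We have
$\p S_0=(S_0+1)\p$ for $\p\in\{\p_t,\p_1,\p_2\}$, and $\p_3S_0=S_0\p_3$. Hence
\begin{gather*}
(\p_t-L)S=(S+1)(\p_t-L),\qquad\dv Su=(S_0+1)\dv u,\\
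\p_3Sb_h-\nabla_hSb_3=(S_0+1)(\p_3b_h-\nabla_hb_3),\qquad
\curl_hSb_h=(S_0+2)\curl_hb_h .
\end{gather*}
So the constraints are preserved, and $\p_3V^\alpha=LW^\alpha$ gives (\ref{p3V}).

Assign degree $0$ to $W$ and $\p_3$, and degree $1$ to $V$, $q$, $\p_t$ and
$\nabla_h$. A monomial $f\p_kg$ of total degree $d$ satisfies
\[
(S_0+d)(f\p_kg)=Sf\,\p_kg+f\,\p_kSg .
\]
The operator $u'\cdot\nabla$ has degree $1$, and
\begin{align*}
(A_{b'}f)_h&=(b_h'^\perp\cdot\nabla_h)f_h^\perp+b_3'\nabla_hf_3-b_h'\p_3f_3,\\
(A_{b'}f)_3&=b_h'\cdot\p_3f_h-b_3'\dv_hf_h,\\
C_0(U',U)&=b_2'\p_3u_1-b_1'\p_3u_2+b_3'\curl_hu_h .
\end{align*}
Thus the $W$ components of $B_0$ have degree $1$ and its $V$ components have
degree $2$. Also $C_0$ has degree $1$, while $B_1$ and $C_1$ have degree $3$.
Therefore
\[
(S+1)B_i(U',U)=B_i(SU',U)+B_i(U',SU)-2i\,B_i(U',U),\qquad i=0,1,
\]
and the same formula holds for $(S_0+1)C_i$. Now (\ref{cona}) and (\ref{qa})
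follow by induction from (\ref{constraint}) and Lemma \ref{ertel}.

For the pressure, put $Sp=(S_0+2)p$. Then
\[
(S+1)\nabla p=\nabla Sp-2\nabla_hp,\qquad(S+1)\nabla_hp=\nabla_h(Sp-2p),
\]
where $\nabla_hp$ is regarded as a horizontal vector in $\R^3$. By induction,
\begin{equation}\label{raw}
\begin{split}
(\p_t-L)U^\alpha+(\nabla p^\alpha,0)=B(U,U^\alpha)
&+\sum_{\substack{|\beta|+|\gamma|\le|\alpha|\\|\gamma|<|\alpha|,\ i=0,1}}
c^{\,i}_{\beta\gamma}B_i(U^\beta,U^\gamma)\\
&+\sum_{|\beta|<|\alpha|}c_\beta(\nabla_hp^\beta,0).
\end{split}
\end{equation}
Apply $\Pi=\nabla\Delta^{-1}\dv$ to the velocity components. The linear terms
disappear, since
$\dv A_{e_3}b^\alpha=\dv_h(\nabla_hb_3^\alpha-\p_3b_h^\alpha)=0$. For fields
satisfying the constraints, the velocity part $B^u$ of $B$ obeys
\[
\dv B^u(U',U)=\sum_{i,j}(\p_ib_j'\,\p_ib_j-\p_iu_j'\,\p_ju_i)-\dv b'\dv b .
\]
This is symmetric in $U',U$. Hence $\Pi B^u(U,U^\alpha)=\Pi B^u(U^\alpha,U)$, in
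which $U^\alpha$ is not differentiated. By induction on $|\alpha|$, each
$\nabla p^\alpha$ is a sum of the kind allowed in (\ref{eqa}). Substituting in
(\ref{raw}) proves (\ref{eqa}).
\end{proof}

\subsection{Proof of Proposition \ref{prop1}}
Let $\varpi=\jb{r-t}^{-1}w$, and define
\[
E^2=\sum_{|\alpha|\le16}\int w|U^\alpha|^2dx,\qquad
D_k^2=\sum_{|\alpha|\le k}\int\varpi|GU^\alpha|^2dx .
\]
We claim that, if $|\beta|+|\gamma|\le16$ and $\max(|\beta|,|\gamma|+1)\le k\le16$,
then
\begin{equation}\label{bil}
\|w^{1/2}\cR\,Q(U^\beta,U^\gamma)\|\lesssim
\ep_1\big(\jb t^{-1}E+\jb t^{-1/2}D_k\big).
\end{equation}
Indeed, one of $|\beta|$ and $|\gamma|+1$ is at most $8$. By (\ref{vertical}) and
(\ref{n1}),
\[
[Q(U^\beta,U^\gamma)]\lesssim
\min\big(\cU_9\,\cU_k,\ \cG_9\,\cU_k+\cU_9\,\cG_k+r^{-1}\cU_9\,\cU_k\big).
\]
If $t\le1$ or $|r-t|\ge t/2$, then $m\sim\jb t$, and we use the first bound.
Otherwise $m=\jb{r-t}$ and $r\sim\jb t$, and we use the second. In both cases
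(\ref{boot}) gives
\[
[Q(U^\beta,U^\gamma)]\lesssim
\ep_1\big(\jb t^{-1}\cU_k+\jb t^{-1/2}\jb{r-t}^{-1/2}\cG_k\big).
\]
Lemma \ref{riesz} now yields (\ref{bil}).

Multiply (\ref{eqa}) by $2wU^\alpha$ and integrate. For each block,
\[
(v,c)\cdot L(v,c)=\dv_h(cv),\qquad|v|^2+c^2+2cv_r=(v_r+c)^2+v_\vt^2 .
\]
Using these identities and (\ref{flux}), we obtain
\[
\begin{split}
\frac d{dt}\int w|U^\alpha|^2+\int w'|GU^\alpha|^2
={}&-\int w'\,U^\alpha\cdot\sigma_B(e_r;U,U^\alpha)\\
&+2\sum\int w\,U^\alpha\cdot\cR\,Q(U^\beta,U^\gamma).
\end{split}
\]
We bound the first term on the right by (\ref{n0}), (\ref{boot}) and
$w'\lesssim w$, and the second by (\ref{bil}). Since $w'\sim\varpi$, there is
$c_0>0$ with
\[
\frac d{dt}E^2+2c_0D_{16}^2\le C\ep_1\big(\jb t^{-1}E+\jb t^{-1/2}D_{16}\big)E
\le C'\ep_1\jb t^{-1}E^2+c_0D_{16}^2 .
\]
For small $\bar\ep$, Gronwall's inequality gives
\begin{equation}\label{E}
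E(t)^2+\int_0^tD_{16}^2\,d\tau\lesssim\ep^2\jb t^{2\eta}.
\end{equation}

Next we bound $D_{15}$ at each fixed time. Let $f=\varpi|GU^\alpha|^2$ with
$|\alpha|\le15$. Integrating $r\p_rf$ by parts,
\[
\frac d{dt}\Big(t\int f\,dx\Big)=\int(S_0f+3f)\,dx .
\]
We have $|S_0\varpi|\lesssim\varpi$, and $S_0$ commutes with $G$. Also
$|GS_0U^\alpha|\le|GSU^\alpha|+|GU^\alpha|$. So the right side is $O(D_{16}^2)$.
By (\ref{E}), and since $D_{15}\le E$ for $t\le1$,
\[
D_{15}\lesssim\ep\jb t^{-1/2+\eta}.
\]
For $|\alpha|\le14$, every term on the right of (\ref{eqa}) and (\ref{cona}) is
covered by (\ref{bil}) with $k=15$. Hence
$\|w^{1/2}\cF_{14}\|\lesssim\ep\jb t^{-1+\eta}$, which completes the proof of
(\ref{en}). \qed

\section{Linear Decay Estimate}\label{linear}

The following estimates are of Klainerman--Sideris type \cite{KS}. Put
\[
H_k=\cU_{k+1}+t\cF_k+t\sum_{|\alpha|\le k}|q^\alpha|_* .
\]
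Fix a smooth function $0\le\chi\le1$ that vanishes on $[0,1]$ and equals $1$ on
$[2,\infty)$, and let $\chi_\ell=\chi(|r-t|/\ell)$.

\begin{lemma}\label{KS}
Let $t\ge t_0$ and $|\alpha|\le k\le14$, and assume that
$\operatorname{supp}q\subset\{r\le2\}$.

\textup{(a)} For $r\ge t/2$,
\[
m|\p_rU^\alpha|_*+t|\p_rGU^\alpha|_*\lesssim H_k .
\]

\textup{(b)} For $1\le\ell\le t/4$,
\[
\|\nabla_h(\chi_\ell U^\alpha)\|+\|\chi_\ell\nabla_hU^\alpha\|
\lesssim\ell^{-1}\|H_k\| .
\]

\textup{(c)} If $\mathbb D\subset\R^2$ is a disc of radius $2$ with center in
$\{r\le t/2\}$, then
\[
\|\cU_k\|_{L^2(\mathbb D)}\lesssim Z_k
+\sqrt{\log t}\,\big(t^{-1}\|\cU_{k+1}\|_{L^2(r\le3t/4)}+\|\cF_k\|\big).
\]
\end{lemma}

\begin{proof}
Let $(v,c)$ be a block of $U^\alpha$. We write $f\equiv g$ if
$|f-g|_*\lesssim H_k$. From $t\p_t=S_0-r\p_r$ and the definition of $H_k$,
\[
t\nabla_hc+r\p_rv\equiv0,\qquad t\dv_hv+r\p_rc\equiv0,\qquad t\curl_hv\equiv0 .
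\]
Angular derivatives are controlled by $\Omega$, so
\[
r\p_rv_r\equiv r\dv_hv,\qquad r\p_rv_\vt\equiv r\curl_hv,\qquad\p_\vt c\equiv0 .
\]
Taking radial components, then adding and subtracting, we find
\[
(t\pm r)(\p_rc\pm\dv_hv)\equiv0 .
\]
Moreover $tr^{-1}\p_\vt c\equiv0$. This is clear for $r\ge t$. For $r\le t$ it
follows from $tr^{-1}\p_\vt c\equiv-r\curl_hv$. Consequently,
\begin{equation}\label{divcurl}
m\big(|\nabla_hc|_*+|\dv_hv|_*+|\curl_hv|_*\big)\lesssim H_k .
\end{equation}
For $r\ge t/2$, we also have $t\p_rv_r\equiv t\dv_hv$ and $t\p_rv_\vt\equiv0$.
This proves (a).

For (b), apply $\|\nabla_hf\|^2=\|\dv_hf\|^2+\|\curl_hf\|^2$ to $f=\chi_\ell v$.
Then use (\ref{divcurl}), the bound $|\nabla\chi_\ell|\lesssim\ell^{-1}$, and the
fact that $m\ge\ell$ on the support of $\chi_\ell$.

For (c), take a cutoff $\zeta$ equal to $1$ on $\{r\le5t/8\}$ and supported in
$\{r\le3t/4\}$, with $|\nabla\zeta|\lesssim1/t$. Recover $\zeta c$ from its
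gradient, and $\zeta v$ from its divergence and curl, by the planar Newton
potential. By Minkowski's inequality and (\ref{divcurl}), for $x_h\in\mathbb D$,
\[
|U^\alpha|_*(x_h)\lesssim
\int_{|y_h|\le3t/4}\frac{H_k(y_h)}{t\,|x_h-y_h|}\,dy_h .
\]
The part of the kernel $|z|^{-1}$ with $|z|\le1$ is integrable, so it is bounded
on $L^2$. The part with $1\le|z|\le2t$ has $L^2$ norm $O(\sqrt{\log t})$, which
handles $\cU_{k+1}$ and $\cF_k$. For the terms $q^\alpha$, we use instead that
this part is at most $1$ and that $q$ is supported in $\{r\le2\}$.
\end{proof}

\section{Proof of Proposition \ref{prop2}}\label{improve}

By (\ref{en}) and (\ref{weight}),
\begin{equation}\label{unw}
\big\|\jb{(r-t)_+}^s\big(\cU_{16}+\jb t\cF_{14}\big)\big\|\lesssim\ep\jb t^{2\eta}.
\end{equation}
For $t\le t_0$, the estimates on $U$ and $Q$ in this section follow from
(\ref{unw}) and Sobolev embedding. We therefore take $t\ge t_0$ when proving
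them.

\subsection{A rough estimate for the potential vorticity}
Let $Y_k=\|\cU_k\|_{L^2(r\le2)}$. We perform the $L^2$ estimate for (\ref{qa})
with $|\alpha|\le k$, where $9\le k\le14$. If $|\beta|\le7$, we put $u^\beta$ in
$L^\infty(r\le2)$. Otherwise $|\gamma|\le6$, and we put $\nabla q^\gamma$ in
$L^\infty$. Sobolev embedding gives
\begin{equation}\label{Z}
\frac d{dt}Z_k\lesssim Y_9Z_k+Y_kZ_9 .
\end{equation}
By (\ref{boot}), $Y_9\lesssim\ep_1\jb t^{-1}$ and $Z_9\le2\delta$. By Lemma
\ref{KS}(c) and (\ref{unw}), $Y_{14}\lesssim Z_{14}+\ep\jb t^{-1+3\eta}$. Thus
\[
\frac d{dt}Z_{14}\lesssim(\ep_1\jb t^{-1}+\delta)Z_{14}+\delta\ep\jb t^{-1+3\eta}.
\]
Since $\delta t\le\ep$, Gronwall's inequality gives
$Z_{14}\lesssim\delta\jb t^{3\eta}$. Combining this with (\ref{unw}) and the
support of $q$,
\begin{equation}\label{M}
\|\cU_{16}\|+\big\|\jb{(r-t)_+}^sH_{14}\big\|\lesssim M:=\ep\jb t^{3\eta}
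=\ep\jb t^{s/4}.
\end{equation}

\subsection{Integrability of the quadratic terms}

\begin{lemma}\label{integrable}
If $Q$ is a null form and $|\beta|+|\gamma|\le12$, then
\[
\|Q(U^\beta,U^\gamma)\|\lesssim M^2\jb t^{-1-s}=\ep^2\jb t^{-1-s/2}.
\]
\end{lemma}

\begin{proof}
Let $\ell=t^{7/8}$, so that $\ell\le t/4$.

\emph{The region $|r-t|\le2\ell$.} For $|\alpha|\le14$, let $g(\rho)$ and
$h(\rho)$ be the $L^2(d\vt)$ norms of $|GU^\alpha|_*$ and $H_{14}$ on the circle
$r=\rho$. For $\rho\ge t/2$ we have $g\lesssim h$, and $|g'|\lesssim h/t$ by
Lemma \ref{KS}(a). We compare $g(r)$ with the mean of $g$ over $[2t,3t]$. By the
Cauchy--Schwarz inequality and (\ref{M}),
\[
g(r)\lesssim\frac1t\int_{t-2\ell}^{3t}h\,d\rho
\lesssim Mt^{-3/2}\big(\ell^{1/2}+t^{1/2-s}\big)\lesssim Mt^{-1-s},
\]
where we used $s\le1/16$. Sobolev embedding on the circle gives
$\cG_{13}\lesssim Mt^{-1-s}$. Lemma \ref{sobolev} with $\lambda=1$ gives
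$\cU_{13}\lesssim Mt^{-1/2}$. By (\ref{n1}) and (\ref{vertical}),
\[
|Q(U^\beta,U^\gamma)|_*\lesssim(\cG_{13}+t^{-1}\cU_{13})\,\cU_{14}
\lesssim Mt^{-1-s}\,\cU_{14},
\]
which is sufficient.

\emph{The region $|r-t|\ge2\ell$.} We apply Ladyzhenskaya's inequality
$\|f\|_{L^4(\R^2)}^2\lesssim\|f\|\|\nabla_hf\|$ to $f=|\chi_\ell U^\alpha|_*$
with $|\alpha|\le14$, and to $f=|\chi_\ell\nabla_hU^\alpha|_*$ with
$|\alpha|\le13$. By Lemma \ref{KS}(b), with $L^4$ norms taken over this region,
\[
\|\cU_{14}\|_{L^4}\lesssim M\ell^{-1/2},\qquad
\sum_{|\alpha|\le13}\big\||\nabla_hU^\alpha|_*\big\|_{L^4}\lesssim M\ell^{-1}.
\]
By (\ref{vertical}) and (\ref{p3V}),
\[
\big\|\sup_{x_3}|U^\beta|\big\|_{L^4}\lesssim M\ell^{-1/2},\qquad
\big\|\sup_{x_3}|V^\beta|\big\|_{L^4}\lesssim M\ell^{-3/4}.
\]
So (\ref{n2}) bounds the $L^2$ norm of $Q$ in this region by
\[
M^2\big(\ell^{-1/2}\ell^{-1}+\ell^{-3/4}\ell^{-1/2}\big)
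\lesssim M^2t^{-35/32}\le M^2t^{-1-s}.\qedhere
\]
\end{proof}

Lemmas \ref{commute} and \ref{integrable} give the bound for $\cF_{12}$ in
(\ref{low}). Since $e^{tL}$ is unitary on $L^2$, Duhamel's formula gives the
bound for $\cU_{12}$.

\subsection{Improved estimates in the interior}
We first show that little energy stays well inside the cone:
\begin{equation}\label{local}
\|\cU_{12}\|_{L^2(r\le3t/4)}\lesssim\ep\,t^{-s/8}.
\end{equation}
For $\lambda\ge1$, let $J_\lambda$ be convolution in $x_h$ with a standard
mollifier supported in the disc of radius $\lambda$. It commutes with $L$ and
$\cR$, and Young's inequality gives
\[
\|J_\lambda f\|\lesssim
\min\big(\|f\|,\ \lambda^{-1}\big\||f|_*\big\|_{L^1(\R^2)}\big).
\]
Let $|\alpha|\le12$. Splitting the data at $r=\lambda$ and using (\ref{data}), we
get $\|J_\lambda U^\alpha(0)\|\lesssim\ep\lambda^{-s}$. For
$|\beta|+|\gamma|\le12$, the $L^1$ norm of $|Q(U^\beta,U^\gamma)|_*$ is
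$O(\|\cU_{14}\|^2)=O(M^2)$. By Duhamel's formula and Lemma \ref{integrable},
\[
\|J_\lambda U^\alpha(t)\|\lesssim\ep\lambda^{-s}
+\ep^2\int_0^t\min\big(\jb\tau^{-1-s/2},\lambda^{-1}\jb\tau^{s/2}\big)\,d\tau
\lesssim\ep\lambda^{-s/4},
\]
where we split the integral at $\tau=\lambda^{1/2}$. Now take $\lambda=t^{1/2}$.
Lemma \ref{KS}(b) with $\ell=t/16$ gives
\[
\|U^\alpha-J_\lambda U^\alpha\|_{L^2(r\le3t/4)}
\lesssim\lambda\|\nabla_hU^\alpha\|_{L^2(r\le7t/8)}\lesssim Mt^{-1/2}.
\]
This proves (\ref{local}).

Insert (\ref{local}), (\ref{low}) and $Z_{11}\le2\delta$ in Lemma \ref{KS}(c).
For each disc $\mathbb D$ as in that lemma,
\begin{equation}\label{disc}
\|\cU_{11}\|_{L^2(\mathbb D)}\lesssim\delta+\ep\jb t^{-1-s/10}.
\end{equation}
Since $\delta\le\ep/t$, Sobolev embedding on $\mathbb D$ gives
$\cG_9\lesssim\cU_9\lesssim\ep/t$ for $r\le t/2$. This is (\ref{dec}) in that
region.

Taking $\mathbb D=\{r\le2\}$ in (\ref{disc}), we obtain
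$\int_0^TY_{11}\,dt\lesssim\ep$. By (\ref{Z}), $Z_{11}\le\delta e^{C\ep}$. Also
$|u|\lesssim Y_{11}$ on $\{r\le2\}$, so a particle starting in $\{r\le1\}$ moves
by $O(\ep)$. By Lemma \ref{ertel}, this proves (\ref{qimp}).

\subsection{Improved estimates near and outside the cone}
On $\{r\ge t/2\}$ the potential vorticity vanishes. So (\ref{low}) gives
$\|H_{10}\|_{L^2(r\ge t/2)}\lesssim\ep$. Let $|\alpha|\le9$, and fix a point with
$r\ge t/2$.

Apply Lemma \ref{sobolev} to $U^\alpha$ with $\lambda=m/2$. The function $m$ is
$1$-Lipschitz in $r$, so it stays comparable to $\lambda$ on $[r,r+\lambda]$.
Lemma \ref{KS}(a) then gives $|U^\alpha|_*^2\lesssim\ep^2t^{-1}m^{-1}$. In the
same way, Lemma \ref{sobolev} applied to $GU^\alpha$ with $\lambda=t$ gives
$|GU^\alpha|_*^2\lesssim\ep^2t^{-2}$. This completes the proof of (\ref{dec}),
and of Proposition \ref{prop2}. \qed

\section{Asymptotic behavior of the solution}\label{asym}

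We finish the proof of the Main Theorem. Suppose that $q(0)=0$. By (\ref{low}),
the integral in
\[
U_+=U(0)+\int_0^\infty e^{-\tau L}(\p_\tau-L)U\,d\tau
\]
converges in $H^{12}$, and (\ref{scat}) holds. For each block, $\curl_hv$ is
invariant under $e^{tL}$, while $\|\curl_hv(t)\|\le\|\cF_0\|\to0$ along the
solution. Hence $\curl_hv=0$ for each block of $e^{tL}U_+$. On such fields
$L^2=\Delta_h$, so every component solves the 2D wave equation. This proves (ii).

Part (iii) follows from Lemma \ref{ertel}, because
\[
\|q(0)\|_{L^\infty}=\|q(t)\|_{L^\infty}
\lesssim\|\nabla u(t)\|_{L^\infty}\big(1+\|b(t)\|_{L^\infty}\big).\qquad\qed
\]

\begin{remark}
For a fixed profile $q(0)/\delta$, the time scale $\ep/\delta$ is optimal for the
estimates (\ref{bounds}). If they hold on $[0,t]$, particles move by
$O(\ep\jb t^{1/2})$, so $m\sim\jb t$ on the support of $q(t)$. This forces
$\|q(0)\|_{L^\infty}\lesssim\ep\jb t^{-1}$.
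\end{remark}

\section*{Appendix: Proof of Theorem \ref{rank2}}

Write $F_k=e_k+f_k$ and $U=(u,f_1,f_2)$. Then (\ref{el}) takes the form
$(\p_t-L)U=B(U,U)-(\nabla p,0,0)$. There are now three blocks,
\[
(v^i,c^i)=\big((f_1^i,f_2^i),u^i\big),\qquad i=1,2,3,
\]
and $L(v,c)=(\nabla_hc,\dv_hv)$ on each. The components of $B$ are
\[
B^u=-u'\cdot\nabla u+\sum_kf_k'\cdot\nabla f_k,\qquad
B^{f_k}=-u'\cdot\nabla f_k+f_k'\cdot\nabla u .
\]
Let $V$ be the third block, and let $W$ consist of the other two. Define $S$ and
$G$ blockwise as before. The rotation also acts on the index $k$:
\[
\Omega U=(\Omega u,\ \Omega f_1+f_2,\ \Omega f_2-f_1).
\]
It commutes with $L$ and obeys the Leibniz rule on $B$. The difference
$\p_\vt GU-G\Omega U$ is now a constant matrix applied to $GU$, which is harmless
in every use of Sobolev embedding above.

The fields $F_k$ are carried by the flow, so $[F_1,F_2]=0$ for all time. This
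says that
\[
\curl_hv^i=C^i(U,U),\qquad C(U',U)=f_2'\cdot\nabla f_1-f_1'\cdot\nabla f_2 .
\]
We set $q=0$ and $\delta=0$, and in the definition of $\cF_k$ we include the
curls of all three blocks. Beyond the block form of $L$, the proofs of
Propositions \ref{prop1} and \ref{prop2} and of (\ref{scat}) use the equations
only through Lemmas \ref{null} and \ref{commute}. So it suffices to verify these
two lemmas.

\emph{Lemma \ref{null}.} Write $e_r=(\omega_1,\omega_2,0)$. The condition $GU=0$
means $f_k=-\omega_ku$. If this holds for both $U'$ and $U$, then for every $\xi$
the symbols of $B^u$, $B^{f_k}$ and $C$ equal $(u'\cdot\xi)u$ multiplied
respectively by
\[
-1+\omega_1^2+\omega_2^2,\qquad\omega_k-\omega_k,\qquad
\omega_2\omega_1-\omega_1\omega_2 .
\]
All three vanish. The coefficients of $\p_3$ are third components, which belong
to $V'$. So $B$ and $C$ are null forms. The identity (\ref{flux}) holds because
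the matrices $\sigma_B(e_j;U',\cdot)$ are symmetric and $\dv u'=\dv f_k'=0$.

\emph{Lemma \ref{commute}.} The vector fields preserve $\dv u=\dv f_k=0$, which
gives (\ref{p3V}). The operators $u'\cdot\nabla$ and $f_k'\cdot\nabla$ have
degree $1$, and $C$ is equivariant under rotations. So the proof applies with
$B_1=C_1=0$. For the pressure, we have
$\dv(\p_1f_1^\alpha+\p_2f_2^\alpha)=0$, and
\[
\dv B^u(U',U)=\sum_{i,j}\Big(\sum_k\p_if_k'^{\,j}\,\p_jf_k^i
-\p_iu'^{\,j}\,\p_ju^i\Big)
\]
is symmetric in $U',U$. Hence (\ref{eqa}) holds, and (\ref{cona}) holds for each
block. This proves Theorem \ref{rank2}. \qed

\end{document}
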